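\documentclass[11pt]{amsart}
\usepackage[margin=1.05in]{geometry}
\usepackage{amssymb,hyperref}
\newcommand{\R}{\mathbb R}
\newcommand{\eps}{\varepsilon}
\newcommand{\C}{\mathcal C}
\newcommand{\W}{\mathcal W}
\newcommand{\T}{\mathcal T}
\newcommand{\sd}{\mathbin{\triangle}}
\newcommand{\II}{\mathrm{II}}
\newcommand{\area}{\operatorname{Area}}
\newcommand{\dist}{\operatorname{dist}}
\renewcommand{\div}{\operatorname{div}}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lem}[theorem]{Lemma}
\newtheorem{conj}[theorem]{Conjecture}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[theorem]{Remark}

\begin{document}

\title[Transition states for the liquid drop model]{Transition states for the liquid drop model via min-max theory}
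\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Bohr and Wheeler defined the fission barrier of a charged drop as a min-max value over volume preserving deformations of the ball, and predicted that it is attained at an equilibrium shape. For every volume at which the ball is metastable, we prove that the min-max value is the total energy of finitely many compact, almost-embedded equilibria with a common Lagrange multiplier. Near the stability threshold there is exactly one, the prolate drop of Bohr and Wheeler, and so their asymptotic formula gives the true barrier. The proof rests on a mountain pass theorem for
\[
\Omega\mapsto \area(\partial\Omega)+\frac12\int_\Omega\int_\Omega\frac{dx\,dy}{|x-y|}
\]
at fixed volume, which assumes neither symmetry nor smallness.
\end{abstract}

\maketitle

\section{Introduction}

In Gamow's liquid drop model, a nucleus is a set $A\subset\R^3$ of prescribed volume $|A|=m$, with energy
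\[
E(A)=P(A)+D(A),\qquad D(A)=\frac12\int_A\varphi_A,\qquad \varphi_A(x)=\int_A\frac{dy}{|x-y|}.
\]
Here $P$ is the perimeter. A smooth set $\Omega$ is critical if its mean curvature satisfies
\begin{equation}\label{EL}
H+\varphi_\Omega=\lambda\quad\text{on }\partial\Omega
\end{equation}
for a constant $\lambda$. The ball $B^m$ of volume $m$ is always critical, and we put $e(m)=E(B^m)$. It is strictly stable for $m<10$. However, two distant balls of volume $m/2$ have less energy as soon as $m>m_*=5(2^{1/3}-1)/(1-2^{-2/3})\approx3.512$. So for $m_*<m<10$ the ball is metastable, and it must cross an energy barrier in order to decay. Following Bohr and Wheeler \cite{BW}, consider
\[
L(m)=\inf_{(A_t)}\Big[\sup_{0\le t\le1}E(A_t)\Big].
\]
The infimum is over all $L^1$-continuous paths of sets of volume $m$ with $A_0=B^m$ and $E(A_1)<e(m)$. The difference $L(m)-e(m)$ is the \emph{fission barrier}.

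The theory of fission in \cite{BW} takes for granted that $L(m)$ is the energy of a solution of \eqref{EL}, the \emph{transition state}. Our main theorem proves this for the whole metastable range, in a form which allows the solution to consist of fragments at infinite distance from one another.

\begin{theorem}\label{main}
Let $m_*<m<10$. There are a constant $\lambda>0$ and finitely many bounded sets $\Omega_1,\dots,\Omega_k$, enclosed by closed, almost-embedded $C^3$ surfaces $\Sigma_1,\dots,\Sigma_k$, such that
\[
H_{\Sigma_j}+\varphi_{\Omega_j}=\lambda,\qquad \sum_{j=1}^k|\Omega_j|=m,\qquad \sum_{j=1}^k\big(\area(\Sigma_j)+D(\Omega_j)\big)=L(m)>e(m).
\]
This collection is a limit of sets which can be reached from $B^m$ by volume preserving paths with $\sup E<L(m)$. If $m\le4$, then each $\Sigma_j$ is mean convex and $\area(\Sigma_j)=P(\Omega_j)$.
\end{theorem}

Precise definitions are in Section \ref{S:prelim}. Close to the stability threshold we can identify the transition state.

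\begin{theorem}\label{near10}
There is $m_0<10$ such that, for $m_0<m<10$, the collection in Theorem \ref{main} is a single embedded drop. It is congruent to the prolate drop of volume $m$ in Theorem \ref{Frank} below.
\end{theorem}

The known expansion of the energy of this drop now gives the Bohr--Wheeler formula for the barrier itself.

\begin{corollary}\label{formula}
As $m\uparrow10$,
\[
\frac{L(m)-e(m)}{P(B^m)}=\frac{98}{135}\Big(1-\frac m{10}\Big)^3+O\big((10-m)^4\big).
\]
\end{corollary}

\begin{rem}
Outside the range of Theorem \ref{near10} we do not determine $k$, and we do not exclude that sheets of $\Sigma_j$ touch. For $4<m\le m_0$ we do not show that the touching set has measure zero, and area is counted with multiplicity. Section \ref{S:conj} explains why one should not expect $k=1$ for all $m$.
\end{rem}

\subsection{Background}
Minimizers of $E$ are now understood. Chodosh and Gianocca \cite{CG} proved that balls are the only minimizers for $m\le m_*$, and that there is no minimizer for $m>m_*$. The positivity of the barrier comes from the following local result.

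\begin{theorem}[Bonacini--Cristoferi \cite{BC}]\label{BCthm}
Let $0<m<10$. There are $c,\alpha_0>0$ such that $E(A)\ge e(m)+c\,\alpha(A)^2$ whenever $|A|=m$ and $\alpha(A):=\inf_x|A\sd(B^m+x)|\le\alpha_0$.
\end{theorem}

Non-spherical equilibria have been found by perturbation methods. For large volume there are the tori of Ren and Wei \cite{RW} and the necklaces of del Pino, Musso, and Z\'u\~niga \cite{dPMZ}; see also \cite{AdPM}. For small volume, del Pino, Frank, and Musso \cite{dPFM} joined two spheres by a neck. Bifurcations from balls are studied in \cite{DGM,F}, and numerically in \cite{CS,XD}. The work closest to ours is due to Frank. Let $R_*$ be the radius of $B^{10}$.

\begin{theorem}[Frank \cite{F}]\label{Frank}
There is a smooth curve $\Omega^s$ of solutions of \eqref{EL}, with $\Omega^0=B^{10}$, which are prolate for $s>0$ and satisfy
\[
|\Omega^s|=10-\frac{30}{7R_*}s+O(s^2),\qquad E(\Omega^s)=e(|\Omega^s|)+\frac{8\pi}{35R_*}s^3+O(s^4).
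\]
Every solution bounded by a radial graph which is $C^{2,\beta}$-close to $\partial B^{10}$, and depends only on $|\omega_3|$ for $\omega\in S^2$, is a ball or one of the $\Omega^s$. Here $0<\beta<1$ is fixed.
\end{theorem}

The introduction of \cite{F} records the expectation that the min-max value corresponds to a saddle point, and that this saddle point is $\Omega^s$. The identification there is conditional on the existence of such a saddle point near the ball. Theorems \ref{main} and \ref{near10} remove this condition.

For the area functional, the existence and regularity of min-max critical points is the content of the Almgren--Pitts theory \cite{P}. Zhou and Zhu \cite{ZZ1,ZZ2} extended it to prescribed mean curvature. Two features of $E$ put it outside these theories: the volume constraint and the non-local term. Our starting point is the work of Mazurowski and Zhou \cite{MZ} on half-volume constant mean curvature hypersurfaces. They trade the constraint for a non-local term $f(|\Omega|)$ in the functional. They then alter the almost-minimizing property so that deformations in disjoint regions can still be added, a property they call quasi-locality. We carry both steps over to the liquid drop.

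\subsection{Motivation and Conjectures}\label{S:conj}
One admissible path shrinks the ball while a second ball grows far away. It shows that
\begin{equation}\label{twoballs}
L(m)\le\max_{0\le t\le m/2}\big(e(t)+e(m-t)\big).
\end{equation}
At $m=5$ the right side exceeds $e(m)$ by about $0.03\,P(B^m)$. According to the computations in \cite{CS}, the symmetric saddle of the same volume lies about three times as high. This numerical comparison is not used below, but it suggests the following picture.

\begin{conj}
There is $m_1\in(m_*,10)$ such that the transition state is a pair of unequal balls for $m_*<m<m_1$, and a single embedded drop for $m_1<m<10$.
\end{conj}

\subsection{Outline of Proof}
We deduce Theorem \ref{main} from a general mountain pass theorem. A collection $(\Sigma_j,\Omega_j)$ of solutions with a common multiplier is called a \emph{fragmented equilibrium}.

\begin{theorem}\label{minmax}
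Let $m>0$. Let $A_0$ be a set of volume $m$, and $\T$ a family of sets of volume $m$. Let $L$ be the infimum of $\sup_tE(A_t)$ over volume preserving paths from $A_0$ to $\T$. Assume that
\[
\max\Big\{E(A_0),\sup_{\T}E\Big\}<L<\infty .
\]
Then there is a fragmented equilibrium of volume $m$ and energy $L$. It is a limit of sets which are joined to $A_0$ by volume preserving paths with $\sup E<L$.
\end{theorem}

\subsubsection{Min-Max Theory}
We first release the volume, by passing to
\[
F(A)=P(A)+m\frac{D(A)}{|A|}-L\Big(\frac{|A|}m\Big)^{2/3}.
\]
The last two terms are semiconcave with respect to a Hilbert norm built from the volume and the Coulomb energy. If each local deformation is charged a multiple of its squared norm, then the charges pay for the interaction between two deformations. This is our version of quasi-locality. A combinatorial argument, modeled on those of Pitts \cite{P}, Colding--De Lellis \cite{CDL}, and De Lellis--Tasnady \cite{DLT}, then produces an almost-minimizing sequence.

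\subsubsection{Regularity}
The regularity proofs in \cite{MZ,P,ZZ1} glue replacements on overlapping annuli by unique continuation. Here a replacement generates its own potential, so it need not solve the same equation as the original set. We instead penalize the distance to the original set and to its area measure, in the spirit of the selection principle of Cicalese and Leonardi \cite{CL}. The replacements then have the same limit as the original sequence, and no gluing is needed.

\subsubsection{The Energy Identity}
Area could still be lost at a point or at infinity. The exponents in $F$ are chosen to prevent this. They fix the multiplier $\lambda$ in terms of $L$, and the virial identities of the fragments then add up to the energy identity.

\subsection{Outline of the paper}
Section \ref{S:prelim} contains definitions and basic estimates. Section \ref{S:minmax} constructs almost-minimizing sequences and proves that their local limits are regular. Section \ref{S:compact} assembles these limits and proves Theorem \ref{minmax}. Theorems \ref{main} and \ref{near10} are proved in Section \ref{S:fission}. Appendix \ref{A:interp} proves an interpolation lemma, and Appendix \ref{A:ball} classifies equilibria near $B^{10}$ without symmetry assumptions.

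\section{Preliminaries}\label{S:prelim}

We refer to \cite{M,S} for sets of finite perimeter, the monotonicity formula, and Allard's theorem. Our notation is as follows.
\begin{itemize}
\item $\C$ is the space of subsets of $\R^3$ with finite volume and finite perimeter, with the metric $|S\sd T|$. A \emph{path} is a continuous map $[0,1]\to\C$.
\item $\mu_A$ is the perimeter measure of $A$, and $P(A;U)=\mu_A(U)$.
\item A set $Y$ is \emph{between} $S$ and $T$ if $S\cap T\subset Y\subset S\cup T$.
\item $\II$ is the second fundamental form. The unit ball has $H=2$.
\item For $w\in L^1\cap L^\infty$ we put $\varphi_w=|x|^{-1}*w$, $D(w)=\frac12\int w\varphi_w$, and
\[
\|w\|^2=D(w)+\Big(\int w\Big)^2 .
\]
\end{itemize}
Since $D(w)=c\int|\xi|^{-2}|\hat w|^2$, the norm $\|\cdot\|$ comes from an inner product. If $|w|\le1$, then $\varphi_w\in C^{1,\beta}$ for every $\beta<1$, and
\begin{equation}\label{pot}
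\sup|\varphi_w|\le C\|w\|_{L^1}^{2/3},\qquad \sup|\nabla\varphi_w|\le C\|w\|_{L^1}^{1/3}.
\end{equation}
In particular, $D$ is Lipschitz on sets of bounded volume. Conversely, if $w=\chi_S-\chi_T$ and $r>0$, then
\begin{equation}\label{L1}
|S\sd T|\le Cr\big(P(S)+P(T)\big)+Cr^{-2}\|w\|^2 .
\end{equation}
To see this, write $|S\sd T|=\int w(w-w*\gamma_r)+\int w\,(w*\gamma_r)$, where $\gamma_r$ is the Gaussian with $\hat\gamma_r=e^{-r^2|\xi|^2}\le r^{-2}|\xi|^{-2}$.

We also need the usual cut and paste inequality. Let $f$ be a linear function with $|\nabla f|=1$, or the distance to a compact set. Put $W=\{f<t\}$ and
\[
Y=(S\cap W)\cup(T\setminus W),\qquad Y'=(T\cap W)\cup(S\setminus W).
\]
Both sets are between $S$ and $T$, and for almost every $t$,
\begin{equation}\label{cut}
P(Y)+P(Y')\le P(S)+P(T)+2\mathcal H^2\big((S\sd T)\cap\{f=t\}\big).
\end{equation}

\subsection{Equilibria}

\begin{defn}\label{ae}
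Let $U$ be open, let $h\in C^1(U)$, let $\Omega$ be measurable, and let $\mu$ be a Radon measure on $U$. We call $(\mu,\Omega)$ an \emph{almost-embedded boundary with mean curvature $h$} in $U$ if every point of $U$ has a cylindrical neighborhood in which the following holds, in suitable Cartesian coordinates.
\begin{itemize}
\item[(i)] $\mu$ is the sum of the area measures of the graphs of $C^3$ functions $u_1\le\dots\le u_q$, where $q\ge0$.
\item[(ii)] The $q+1$ regions $\{z<u_1\},\{u_1<z<u_2\},\dots,\{z>u_q\}$ are labeled alternately inside and outside, and $\Omega$ is the union of the inside regions up to a null set.
\item[(iii)] With the orientation given by (ii), each graph has mean curvature $h$.
\end{itemize}
\end{defn}

The ordered graphs fit together to an immersed surface $\Sigma$ with $\area(\Sigma)=\mu(U)$, and we also write $(\Sigma,\Omega)$ for the pair. Integrating by parts on each graph gives
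\begin{equation}\label{fv}
\int\div_\Sigma X\,d\mu=\int_\Omega\div(hX),\qquad X\in C^1_c(U;\R^3).
\end{equation}

\begin{defn}
An \emph{equilibrium} with multiplier $\lambda$ is an almost-embedded boundary $(\Sigma,\Omega)$ in $\R^3$ with mean curvature $\lambda-\varphi_\Omega$, such that $0<\area(\Sigma)<\infty$ and $|\Omega|<\infty$. Its energy is $\area(\Sigma)+D(\Omega)$.

A \emph{fragmented equilibrium} is a finite list of equilibria $(\Sigma_j,\Omega_j)$ with the same multiplier. Its volume and energy are the sums over $j$. It is the \emph{limit} of a sequence $A_i\in\C$ if there are points $x_i^j$ with $|x_i^j-x_i^l|\to\infty$ for $j\ne l$ and
\[
\Big|A_i\sd\bigcup_j(\Omega_j+x_i^j)\Big|\to0 .
\]
\end{defn}

The next lemma contains the classical virial identity; compare \cite{F}.

\begin{lem}\label{virial}
Let $(\Sigma,\Omega)$ be an equilibrium with $|\lambda|\le M$ and $|\Omega|\le M$. Then $\Sigma$ and $\Omega$ are bounded,
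\begin{equation}\label{vir}
2\area(\Sigma)+5D(\Omega)=3\lambda|\Omega|,
\end{equation}
and $|\Omega|\ge v_0$ for a constant $v_0=v_0(M)>0$.
\end{lem}

\begin{proof}
By \eqref{pot}, the mean curvature is bounded in terms of $M$. The monotonicity formula gives $\mu(B_1(x))\ge a_0(M)>0$ for every $x\in\Sigma$. Hence $\Sigma$ is bounded, and so is $\Omega$ because its volume is finite. Now take $X=x$ in \eqref{fv}, and use $\int_\Omega x\cdot\nabla\varphi_\Omega=-D(\Omega)$. This gives \eqref{vir}, and therefore $3M|\Omega|\ge2a_0$.
\end{proof}

\subsection{The F Functional}
Fix $m,L>0$. All constants below are uniform when $(m,L)$ varies in a compact subset of $(0,\infty)^2$.

\begin{defn}
For $A\in\C$ with $|A|>0$, define
\[
N(A)=m\frac{D(A)}{|A|}-L\Big(\frac{|A|}m\Big)^{2/3},\qquad F(A)=P(A)+N(A).
\]
\end{defn}

Let $\hat A=(m/|A|)^{1/3}A$ be the dilate of $A$ with volume $m$. By scaling,
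\begin{equation}\label{scale}
F(A)=(|A|/m)^{2/3}\big(E(\hat A)-L\big).
\end{equation}
The derivative of $N$ at $A$ is $-h_A$, where
\begin{equation}\label{hA}
h_A=\lambda_A-\frac m{|A|}\varphi_A,\qquad \lambda_A=\frac{mD(A)}{|A|^2}+\frac{2L}{3m^{2/3}|A|^{1/3}}.
\end{equation}

\begin{lem}\label{taylor}
There is a constant $K>0$ with the following property. If $m/2\le|A|\le2m$ and $w=\chi_\Theta-\chi_A$ satisfies $\|w\|\le m/4$, then
\[
N(\Theta)\le N(A)-\int h_Aw+K\|w\|^2 .
\]
\end{lem}

\begin{proof}
We have $|\Theta|-|A|=\int w$ and $D(\Theta)-D(A)=\int\varphi_Aw+D(w)$. By Cauchy--Schwarz, $|\int\varphi_Aw|\le2D(A)^{1/2}\|w\|$. Now apply Taylor's theorem to the function $(d,v)\mapsto md/v-L(v/m)^{2/3}$ on a bounded part of $\{v\ge m/4\}$.
\end{proof}

\subsection{Min-Max Notions}
Write $S\sim T$ if $S$ and $T$ are joined by a path of sets of positive volume along which $\sup F<0$. In the setting of Theorem \ref{minmax}, the \emph{well} of $A_0$ is
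\[
\W=\{A\in\C: A\sim A_0\}.
\]
By \eqref{scale}, rescaling such a path gives a volume preserving path with $\sup E<L$. Therefore
\begin{equation}\label{well}
A\in\W\quad\Longrightarrow\quad\hat A\in\W\ \text{ and }\ \hat A\notin\T .
\end{equation}

Nearby sets can always be joined at small cost. The proof is in Appendix \ref{A:interp}.

\begin{lem}\label{interp}
Any $S,T\in\C$ are joined by a path of sets $Y_t$ between $S$ and $T$ with
\[
P(Y_t)\le\max\{P(S),P(T)\}+C|S\sd T|^{2/3},
\]
where $C$ is an absolute constant.
\end{lem}

\section{Min-Max for F}\label{S:minmax}

In this section we produce an almost-minimizing sequence at the level $F=0$, and show that its local limits are regular.

\subsection{The Almost-Minimizing Property}
For $m/2\le|A|\le2m$ and $w=\chi_\Theta-\chi_A$, put
\[
G_A(\Theta)=P(\Theta)-P(A)-\int h_Aw+2K\|w\|^2 .
\]
The following inequality plays the role of the quasi-locality estimate of \cite{MZ}.

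\begin{prop}\label{ql}
Suppose $w_j=\chi_{\Theta_j}-\chi_A$, $j=1,2$, have disjoint compact supports and $\|w_j\|\le m/8$. Define $\Theta$ by $\chi_\Theta=\chi_A+w_1+w_2$. Then
\[
F(\Theta)\le F(A)+G_A(\Theta_1)+G_A(\Theta_2).
\]
\end{prop}

\begin{proof}
The two changes in perimeter add. For the remaining terms, use Lemma \ref{taylor} and the inequality $\|w_1+w_2\|^2\le2\|w_1\|^2+2\|w_2\|^2$.
\end{proof}

From now on $0<\delta\le\eps\le\min\{1,m^2/128\}$.

\begin{defn}\label{am}
An \emph{$(\eps,\delta)$-deformation} of $A$ in an open set $U$ is a path $\Theta_t$ with $\Theta_0=A$ such that
\begin{itemize}
\item[(i)] all $\Theta_t$ agree with $A$ outside a fixed compact subset of $U$, called the support,
\item[(ii)] $\|\chi_{\Theta_t}-\chi_A\|^2\le2\eps$ and $G_A(\Theta_t)\le\delta$ for all $t$,
\item[(iii)] $G_A(\Theta_1)\le-\eps$.
\end{itemize}
If there is no such path, then $A$ is \emph{$(\eps,\delta)$-almost-minimizing} in $U$.
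\end{defn}

It will be useful to let the parameters vary along a sequence.

\begin{defn}\label{amseq}
Let $(m_i,L_i)\to(m,L)$, and let $F_i$ be the corresponding functionals. A sequence $A_i\in\C$ is \emph{almost-minimizing} if $|A_i|\to m$, $F_i(A_i)\to0$, and there are $0<\delta_i\le\eps_i\to0$ and $r_i\to0$ such that:
\begin{itemize}
\item[(R)] For all $x\in\R^3$ and $\rho\ge r_i$, the set $A_i$ is $(\eps_i,\delta_i)$-almost-minimizing in $B_\rho(x)$ or in $\R^3\setminus\overline B_{5\rho}(x)$.
\end{itemize}
\end{defn}

\begin{prop}\label{comb}
Under the hypotheses of Theorem \ref{minmax}, there are an almost-minimizing sequence $A_i$, with $(m_i,L_i)=(m,L)$, and sets $A_i'\in\W$ with $|A_i\sd A_i'|\to0$.
\end{prop}

\begin{proof}
Fix $\delta>0$ so small that $F<-4\delta$ at $A_0$ and on $\T$. Put $\eps=4\delta$. Choose a volume preserving path from $A_0$ to $\T$ with $\sup F<\delta$. Let $\sigma\in(0,\delta)$. In this proof, $o(1)$ refers to the limit $\sigma\to0$ with $\delta$ and the path fixed.

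Choose finitely many sets along the path, including its ends, so that consecutive ones are at distance at most $\sigma$. Between each consecutive pair, insert a set of least perimeter among the sets between them. It exists by the direct method, since all competitors lie in a fixed set of finite volume. For small $\sigma$ we obtain a list $S^0=A_0,S^1,\dots,S^n\in\T$ with
\[
|S^j\sd S^{j+1}|\le\sigma,\qquad \big||S^j|-m\big|\le\sigma,\qquad F(S^j)\le\delta .
\]
In each consecutive pair of this list, one member has least perimeter among the sets between the two.

Call a member $S$ of the list \emph{low} if $F(S)\le-4\delta$. Call it \emph{reducible} if it is not low and, for some $x$ and some $\rho\ge\delta$, it has $(\eps,\delta)$-deformations both in $B_\rho(x)$ and in $\R^3\setminus\overline B_{5\rho}(x)$. Fix two such deformations, and call their endpoints the \emph{representatives} of $S$. A low set is its own representative.

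Every representative has $F\le-3\delta$, by Proposition \ref{ql}. The two representatives of a reducible set are equivalent under $\sim$. Indeed, start with the first deformation completed, perform the second, and then undo the first. Along this path $F\le\delta+\delta-\eps<0$.

\medskip
\emph{Claim.} If $\sigma$ is small and $S,T$ are consecutive members, each low or reducible, then their representatives are equivalent.
\medskip

By Lemma \ref{interp}, any two of the sets below which have $F\le-\delta/4$ and are at distance at most $\sigma$ are equivalent. This settles the case where $S$ and $T$ are both low.

For the other cases, let $Z,Z'$ be compact sets at distance at least $\delta$. Apply \eqref{cut} with $f=\dist(\cdot,Z)$, choosing $t\in(0,\delta)$ by the coarea formula. We obtain sets $Y,Y'$ between $S$ and $T$ with
\begin{equation}\label{hybrid}
P(Y)+P(Y')\le P(S)+P(T)+4\sigma/\delta .
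\end{equation}
The set $Y$ agrees with $S$ near $Z$ and with $T$ near $Z'$, and the opposite holds for $Y'$. The values of $N$ at these four sets differ by $o(1)$. By \eqref{pot}, so do the functions $h_S,h_T,h_Y,h_{Y'}$, uniformly on $\R^3$. Hence a deformation of $S$ supported in $Z$ can be performed on $Y$ instead, and the values of $G_Y$ along it differ from those of $G_S$ by $o(1)$. The same is true for the other three matching pairs.

Suppose $S$ is reducible and $T$ is low. Let $Z,Z'$ be the supports of the two deformations of $S$. By \eqref{hybrid}, one of $Y,Y'$ has $F\le-3\delta/2+o(1)$. That set agrees with $S$ near the support of one of the deformations, so we may perform this deformation on it. The resulting path has $F\le-\delta/2+o(1)$. It starts within distance $\sigma$ of $T$, and ends within distance $\sigma$ of a representative of $S$. This proves the claim in this case.

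Suppose finally that $S$ and $T$ are both reducible. Let the two balls be $B_\rho(x)$ and $B_{\rho'}(x')$, with $\rho\le\rho'$. Either they are at distance at least $\rho'$, or $B_\rho(x)\subset B_{4\rho'}(x')$. In both cases we can select a deformation $S_s$ of $S$ and a deformation $T_t$ of $T$ whose supports $Z,Z'$ are at distance at least $\delta$. After relabeling, $T$ has least perimeter among the sets between $S$ and $T$. Then $P(Y')\ge P(T)$, so \eqref{hybrid} gives $F(Y)\le\delta+o(1)$. Let $Y_{s,t}$ be the result of performing both deformations on $Y$. By Proposition \ref{ql},
\[
F(Y_{s,t})\le\delta+G_S(S_s)+G_T(T_t)+o(1).
\]
The right side is at most $-2\delta+o(1)$ if $s=1$ or $t=1$. Hence $Y_{1,0}\sim Y_{1,1}\sim Y_{0,1}$. The first of these sets is within distance $\sigma$ of $S_1$, and the last is within distance $\sigma$ of $T_1$. The claim follows.

By \eqref{well}, $S^0$ and $S^n$ are not equivalent. So there is a first member $S^j$ which is neither low nor reducible, and $j\ge1$. It has $|F(S^j)|\le4\delta$ and satisfies (R) for $\rho\ge\delta$. The representatives of $S^{j-1}$ belong to $\W$. Their perimeters are bounded, so by Definition \ref{am}(ii) and \eqref{L1} their distance to $S^j$ tends to $0$ with $\delta$. Now let $\delta\to0$ along a sequence.
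\end{proof}

\subsection{Replacements}
Fix $\Lambda_0$ and consider sets $A$ with $m/2\le|A|\le2m$ and $P(A)\le\Lambda_0$. There is $\Lambda\ge\Lambda_0$ such that every set satisfying the inequalities in Definition \ref{am}(ii) has perimeter at most $\Lambda$. Choose $\psi_1,\psi_2,\ldots\in C_c^\infty(\R^3)$ with dense span in $C_0(\R^3)$ and with $\|\psi_k\|_{C^3}^2\le1/(8\Lambda)$. For a finite signed measure $\tau$, put
\[
|\tau|_*^2=\sum_{k\ge1}2^{-k}\Big(\int\psi_k\,d\tau\Big)^2 .
\]
A bounded sequence with $|\tau_i|_*\to0$ converges weakly to $0$.

\begin{prop}\label{repl}
Suppose $A$ is $(\eps,\delta)$-almost-minimizing in $U$. Let $Z\subset U$ be a closed ball of radius at most $1$. There is $\Theta\in\C$, equal to $A$ outside $Z$, with the following properties, where $w=\chi_\Theta-\chi_A$.
\begin{itemize}
\item[(i)] $P(\Theta)\le\Lambda$ and $\|w\|^2+|\mu_\Theta-\mu_A|_*^2\le\eps$.
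\item[(ii)] In the interior of $Z$, $\partial\Theta$ is an embedded $C^3$ surface with outer normal $\nu$, and
\begin{equation}\label{ELrepl}
(1+a)H+\partial_\nu a=g,\qquad g=h_A-(2K+1)\Big(\varphi_w+2\int w\Big).
\end{equation}
Here $a$ is a function on $\R^3$ with $\|a\|_{C^3}\le\min\{\frac12,C\sqrt\eps\}$.
\item[(iii)] In the interior of $Z$, $|\II|(x)\le C/\dist(x,\partial Z)$.
\end{itemize}
The constant $C$ depends only on $m$, $L$, and $\Lambda_0$.
\end{prop}

\begin{proof}
\emph{Step 1: a constrained minimization problem.} Put $G'(S)=G_A(S)+\|\chi_S-\chi_A\|^2$. Let $\mathcal A$ be the set of endpoints of paths which start at $A$, agree with $A$ outside $Z$, and satisfy $G'\le\delta$ throughout. Along such a path $\|\chi_S-\chi_A\|^2<2\eps$. Otherwise, at the first time of equality we would have $G_A\le\delta-2\eps\le-\eps$, and stopping there would give an $(\eps,\delta)$-deformation. It follows that $P\le\Lambda$ and $G_A>-\eps$ on $\mathcal A$.

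The functional $G'-P$ is Lipschitz on sets of bounded volume. So Lemma \ref{interp} provides $\sigma_0>0$ with the following property.
\begin{itemize}
\item[($*$)] Suppose $S\in\mathcal A$, $T=A$ outside $Z$, $G'(S)\le0$, $G'(T)\le0$, and $|S\sd T|\le\sigma_0$. Then $T\in\mathcal A$.
\end{itemize}
We minimize over $\mathcal A$ the functional
\[
J(S)=G'(S)+|\mu_S-\mu_A|_*^2 .
\]
It depends on the perimeter measure through $\Psi(\mu)=\mu(\R^3)+|\mu-\mu_A|_*^2$. Define
\[
a_\mu=2\sum_k2^{-k}\Big(\int\psi_k\,d(\mu-\mu_A)\Big)\psi_k .
\]
If $\mu$ has mass at most $\Lambda$, then $\|a_\mu\|_{C^3}\le\min\{\frac12,C|\mu-\mu_A|_*\}$. Since $\Psi$ is quadratic,
\begin{equation}\label{quad}
\Psi(\mu')-\Psi(\mu)=\int\big(1+a_{(\mu+\mu')/2}\big)\,d(\mu'-\mu).
\end{equation}
In particular, $\Psi$ is monotone on measures of mass at most $\Lambda$.

Take a minimizing sequence $S_n$ with $J(S_n)\le J(A)=0$. These sets agree outside $Z$. So, along a subsequence, $S_n\to\Theta$ and $\mu_{S_n}\rightharpoonup\mu\ge\mu_\Theta$, and $\Psi(\mu_{S_n})\to\Psi(\mu)\ge\Psi(\mu_\Theta)$. Thus $G'(\Theta)\le J(\Theta)\le\inf_{\mathcal A}J\le0$. By ($*$), $\Theta$ belongs to $\mathcal A$ and is a minimizer. The inequalities $J(\Theta)\le0$ and $G_A(\Theta)>-\eps$ give (i). Applying ($*$) once more, we see that
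\begin{equation}\label{locmin}
J(T)\ge J(\Theta)\quad\text{whenever }T=A\text{ outside }Z\text{ and }|T\sd\Theta|\le\sigma_0 .
\end{equation}

\emph{Step 2: smoothness.} Let $B_r\subset Z$ be a ball of volume at most $\sigma_0$, and let $T\sd\Theta\Subset B_r$. Then
\[
P(\Theta;B_r)\le(1+Cr)P(T;B_r)+Cr^3 .
\]
This is trivial if $P(T)>P(\Theta)$. Otherwise it follows from \eqref{locmin} and \eqref{quad}, because the weight in \eqref{quad} is Lipschitz and at least $\frac12$. Removing from $\Theta$ a concentric ball whose radius tends to $r$ gives $P(\Theta;B_r)\le Cr^2$. Hence $P(\Theta;B_r)\le P(T;B_r)+Cr^3$ for all such $T$. By Tamanini's theorem \cite{T}, a subset of $\R^3$ with this property has embedded $C^{1,\beta}$ boundary for some $\beta>0$.

Let $a=a_{\mu_\Theta}$, and let $g$ be as in \eqref{ELrepl}. Put $I(T)=\int(1+a)\,d\mu_T-\int_Tg$. Expanding the squares gives
\begin{equation}\label{expand}
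J(T)-J(\Theta)=I(T)-I(\Theta)+(2K+1)\|\chi_T-\chi_\Theta\|^2+|\mu_T-\mu_\Theta|_*^2 .
\end{equation}
The last two terms are $o(t)$ along the flow of a vector field. So $\Theta$ is critical for $I$ in the interior of $Z$, which is \eqref{ELrepl}. Since $g\in C^{1,\beta}$, Schauder theory shows that $\partial\Theta$ is $C^{3,\beta}$ there. By \eqref{pot}, both $\|g\|_{C^1}$ and $|H|$ are at most $C$.

\emph{Step 3: the curvature estimate.} Let $\zeta$ be a $C^2$ function on $\Gamma=\partial\Theta\cap\operatorname{int}Z$ with compact support. Let $T$ be bounded by the normal graph of $t\zeta$. The second derivative of $I(T)$ at $t=0$ is
\[
\int_\Gamma(1+a)\big(|\nabla\zeta|^2-|\II|^2\zeta^2\big)+\big(H\partial_\nu a+\nabla^2a(\nu,\nu)-\partial_\nu g\big)\zeta^2 .
\]
After division by $t^2$, the two squared norms in \eqref{expand} tend to
\[
\frac12\int_\Gamma\int_\Gamma\frac{\zeta(x)\zeta(y)}{|x-y|}+\Big(\int_\Gamma\zeta\Big)^2
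\quad\text{and}\quad
\sum_k2^{-k}\Big(\int_\Gamma(H\psi_k+\partial_\nu\psi_k)\zeta\Big)^2 .
\]
Since $\area(\Gamma)\le\Lambda$, we conclude from \eqref{locmin} that
\begin{equation}\label{stab}
\int_\Gamma(1+a)|\II|^2\zeta^2\le\int_\Gamma(1+a)|\nabla\zeta|^2+C\int_\Gamma\zeta^2+C\int_\Gamma\int_\Gamma\frac{|\zeta(x)\zeta(y)|}{|x-y|}.
\end{equation}

Suppose (iii) fails for every $C$. By point picking, we find surfaces $\Gamma_n$ as above, points $x_n\in\Gamma_n$, and scales $s_n\to0$ such that $(\Gamma_n-x_n)/s_n$ has $|\II|=1$ at the origin, and has $|\II|\le2$ and no boundary in balls whose radii tend to infinity. By \eqref{ELrepl}, the rescaled mean curvatures tend to $0$ in the Lipschitz norm. So a subsequence converges in $C^2$, as pointed immersions, to a complete, two-sided, non-flat minimal surface.

Transplant a compactly supported test function from the limit to $\Gamma_n$. The last two terms of \eqref{stab} are then $O(s_n^2)$ and $O(s_n^3)$, and the weight $1+a$ tends to a positive constant along a subsequence. Hence the limit is stable. But a complete, two-sided, stable minimal surface in $\R^3$ is a plane \cite{dCP,FCS}. This contradiction proves (iii).
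\end{proof}

\subsection{Regularity}
The replacements have the same limit as the sets they replace, so their curvature estimates pass directly to that limit.

\begin{prop}\label{reg}
Let $A_i$ be an almost-minimizing sequence with $\lambda_{A_i}\to\lambda$. Suppose that $A_i\to\Omega$ in $L^1_{\rm loc}$ and $|\Omega|>0$. Then there is a surface $\Sigma$ such that $(\Sigma,\Omega)$ is an equilibrium with multiplier $\lambda$.
\end{prop}

\begin{proof}
The perimeters $P(A_i)$ are bounded, so we may assume $\mu_{A_i}\rightharpoonup\mu$. The part of $A_i$ at distance more than $R$ from a point contributes $O(1/R)$ to the potential there and to its gradient. Together with \eqref{pot}, this gives $h_{A_i}\to h:=\lambda-\varphi_\Omega$ in $C^1_{\rm loc}$.

After passing to a subsequence, one of two things happens. Either there is $\rho>0$ such that every $A_i$ is $(\eps_i,\delta_i)$-almost-minimizing in all balls of radius $\rho$, or this property fails in balls $B_{\rho_i}(p_i)$ with $r_i\le\rho_i\to0$. In the second case, (R) shows that it holds outside $\overline B_{5\rho_i}(p_i)$, and we may assume that $p_i$ tends to infinity or to a point $p$. So every point, with the possible exception of $p$, is the center of a ball $Z$ to which Proposition \ref{repl} applies for all large $i$. At points $y$ near $p$, the radius can be taken to be $|y-p|/2$.

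Let $\Theta_i$ be the replacements in such a ball. By Proposition \ref{repl}(i) and \eqref{L1}, we have $|\Theta_i\sd A_i|\to0$ and $\mu_{\Theta_i}\rightharpoonup\mu$. In \eqref{ELrepl} we therefore have $a_i\to0$ in $C^3$ and $g_i\to h$ in $C^1(Z)$. The surfaces $\partial\Theta_i$ are embedded, with bounded area and locally bounded curvature. So near each interior point of $Z$ they consist of a bounded number of disjoint graphs over one plane. A subsequence of these converges in $C^2$ to ordered graphs with mean curvature $h$, which are $C^3$ by Schauder theory. The regions between the graphs belong alternately to $\Theta_i$ and to its complement. Thus $(\mu,\Omega)$ is an almost-embedded boundary with mean curvature $h$ away from $p$. Near $p$ it satisfies $|\II|(y)\le C/|y-p|$.

It remains to remove the singularity at $p$. The argument is standard; compare \cite[Section 6]{ZZ1}. Put $p=0$, and discard the atom of $\mu$ at $0$, if there is one. We may assume that $0$ still lies in the support. If $X(0)=0$, then cutting off $X$ at scale $t$ produces an error $O(\mu(B_{2t})+t^3)=o(1)$ in \eqref{fv}. So \eqref{fv} holds for such fields. This is enough for the monotonicity formula at $0$, and hence $\mu(B_t)\le Ct^2$. For an arbitrary field the cut-off error is now $O(t)$. Thus $\Sigma$ has bounded generalized mean curvature across $0$.

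By the curvature bound, blow-ups of $\Sigma$ at $0$ converge graphically, away from the vertex, to stationary cones whose sheets do not cross. The link of such a cone consists of great circles which do not cross, so the cone is a plane. Its multiplicity is the density $q$ of $\mu$ at $0$. Consequently, for each small $t$, the part of $\Sigma$ in $B_{4t}\setminus B_t$ consists of $q$ nearly flat graphs over some plane. They are single valued because the sheets are ordered.

Matching the graphs in overlapping annuli, we write $\Sigma$ near $0$ as a union of $q$ punctured discs. Each has density one at $0$ and, by the same cut-off argument, bounded generalized mean curvature across $0$. Allard's theorem shows that each extends to a $C^{1,\beta}$ graph through $0$, and Schauder theory shows that it is $C^3$. The discs do not cross, so they are ordered graphs over a common plane. Hence Definition \ref{ae} holds at $0$ as well.

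Finally, $\area(\Sigma)<\infty$, and $\Sigma\neq\emptyset$ because $0<|\Omega|\le m$.
\end{proof}

\section{Compactness}\label{S:compact}

We now collect the local limits of an almost-minimizing sequence and show that they carry all of its volume and energy. The decomposition is of the kind used for generalized minimizers by Kn\"upfer, Muratov, and Novaga \cite{KMN}.

\begin{prop}\label{compact}
Every almost-minimizing sequence has a subsequence whose limit is a fragmented equilibrium of volume $m$ and energy $L$.
\end{prop}

\begin{proof}
We may assume $D(A_i)\to D_\infty$. Then \eqref{hA} gives
\begin{equation}\label{lambda}
\lambda_{A_i}\to\lambda=\frac{2L+3D_\infty}{3m}.
\end{equation}

Suppose sequences $x_i^1,\dots,x_i^{j-1}$ have been chosen. Suppose also that, along a subsequence, there are points $x_i^j$ whose distances to all of them tend to infinity, with $\liminf|A_i\cap B_1(x_i^j)|>0$. The translates $A_i-x_i^j$ form an almost-minimizing sequence. By Proposition \ref{reg}, a subsequence converges in $L^1_{\rm loc}$ to a set $\Omega_j$, where $(\Sigma_j,\Omega_j)$ is an equilibrium with multiplier $\lambda$. By Lemma \ref{virial}, the volumes $|\Omega_j|$ have a uniform positive lower bound. Their sum is at most $m$, so this process stops after finitely many steps.

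Choose $R_i\to\infty$ so slowly that the balls $B_{R_i}(x_i^j)$ are disjoint and $(A_i-x_i^j)\cap B_{R_i}\to\Omega_j$ in $L^1$. Tile $\R^3$ by unit cubes, and let $\mathcal Q_i$ consist of the cubes which are not contained in one of these balls. Since the process has stopped, $\eta_i=\sup_{Q\in\mathcal Q_i}|A_i\cap Q|\to0$. The relative isoperimetric inequality gives
\[
\sum_{Q\in\mathcal Q_i}|A_i\cap Q|\le C\eta_i^{1/3}\sum_{Q\in\mathcal Q_i}P(A_i;\operatorname{int}Q)\to0 .
\]
So the list $(\Sigma_j,\Omega_j)$ is the limit of $A_i$. In particular, $\sum|\Omega_j|=m$ and $\sum D(\Omega_j)=D_\infty$.

Now add the identities \eqref{vir} and use \eqref{lambda}:
\[
2\sum_j\area(\Sigma_j)=3\lambda m-5D_\infty=2L-2D_\infty .
\]
This says that the total energy is $L$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{minmax}]
Apply Proposition \ref{compact} to the sequence from Proposition \ref{comb}. The resulting fragmented equilibrium is also the limit of $A_i'\in\W$. Since $|A_i'|\to m$, it is the limit of the dilates $\hat A_i'$ too, with the centers dilated accordingly. These sets are joined to $A_0$ by volume preserving paths with $\sup E<L$.
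\end{proof}

\section{Constructing Transition States}\label{S:fission}

Throughout this section $m_*<m<10$, $A_0=B^m$, and $\T=\{A:|A|=m,\ E(A)<e(m)\}$. Thus $L=L(m)$. We write $\W_m$ for the family of sets of volume $m$ in the well.

\subsection{Existence}

\begin{proof}[Proof of Theorem \ref{main}]
By Theorem \ref{BCthm}, every set in $\T$ has $\alpha>\alpha_0$. So every admissible path contains a set with $\alpha=\alpha_0$, and $L(m)\ge e(m)+c\alpha_0^2$. Also $L(m)<\infty$ by \eqref{twoballs}. Theorem \ref{minmax} and \eqref{lambda} now give everything except the last assertion.

Let $\Omega$ be one of the fragments and fix a point, which we take as the origin. Let $B$ be the ball centered at $0$ with $\varphi_B(0)=\varphi_\Omega(0)$, and put $w=\chi_\Omega-\chi_B$. Since $\int w/|x|=0$,
\[
D(\Omega)-D(B)\ge\int\varphi_Bw=\int\Big(\varphi_B-\frac{|B|}{|x|}\Big)w\ge0 .
\]
The last inequality holds because both factors are non-positive on $B$, and the first vanishes outside $B$.

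Let $R$ be the radius of $B^m$, and define $t>0$ by $\sum_jD(\Omega_j)=t^5D(B^m)$. We have shown that $B$ has radius at most $tR$. Therefore $\sup\varphi_\Omega\le2\pi t^2R^2=3mt^2/(2R)$. On the other hand, $P(B^m)=3m/R$ and $D(B^m)=3m^2/(5R)$. So \eqref{lambda} and $L(m)>e(m)$ give
\[
R\big(\lambda-\sup\varphi_\Omega\big)>2+m\Big(\frac25+\frac35t^5-\frac32t^2\Big)\ge2-\frac m2 .
\]
Hence $H>0$ when $m\le4$. Adjacent sheets have opposite orientations. If two of them coincided on a set of positive area, then their second derivatives would agree almost everywhere on it, which forces $H=0$ there. So the touching set has measure zero, and $\area(\Sigma_j)=P(\Omega_j)$.
\end{proof}

\subsection{The Bohr--Wheeler Formula}
For a fragmented equilibrium of volume $m$, define
\[
\alpha=2m-2\max_j\sup_x|\Omega_j\cap(B^m+x)| .
\]
This extends the asymmetry in Theorem \ref{BCthm}, and it is continuous under the limits of Section \ref{S:prelim}. The following classification is proved in Appendix \ref{A:ball}.

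\begin{prop}\label{class}
There is $\eta>0$ with the following property. Suppose a fragmented equilibrium has volume within $\eta$ of $10$, energy within $\eta$ of $e(10)$, and $\alpha\le\eta$. Then it is a single embedded drop. It is either a ball or congruent to the unique $\Omega^s$ with $s$ near $0$ which has the same volume. In particular, if the volume is $10$, then it is a ball.
\end{prop}

To apply this, we show that the well becomes both shallow and narrow as $m\uparrow10$.

\begin{lem}\label{shallow}
The barrier $b(m)=L(m)-e(m)$ tends to $0$ as $m\uparrow10$.
\end{lem}

\begin{proof}
Let $S_\theta$ be the prolate spheroid of volume $m$ and eccentricity $\theta$. The classical formulas for its area and Coulomb energy give
\begin{align*}
\frac{P(S_\theta)}{P(B^m)}&=\frac{(1-\theta^2)^{1/3}}2\Big(1+\frac{\arcsin\theta}{\theta\sqrt{1-\theta^2}}\Big)=1+\frac{2\theta^4}{45}+\frac{116\,\theta^6}{2835}+O(\theta^8),\\
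\frac{D(S_\theta)}{D(B^m)}&=(1-\theta^2)^{1/3}\,\frac{\operatorname{artanh}\theta}\theta=1-\frac{\theta^4}{45}-\frac{64\,\theta^6}{2835}+O(\theta^8).
\end{align*}
Also $D(B^m)=\frac m5P(B^m)$. So when $m=10$ there is $\theta_0>0$ such that $E(S_\theta)<e(10)$ for $0<\theta\le\theta_0$. For $m$ close to $10$, the path $(S_\theta)_{0\le\theta\le\theta_0}$ therefore ends in $\T$, and its maximal energy tends to $e(10)$.
\end{proof}

\begin{prop}\label{narrow}
If $m<10$ is close enough to $10$, then $\alpha<\eta$ on $\W_m$.
\end{prop}

\begin{proof}
Suppose not. Since $\W_m$ is path connected and contains $B^m$, there are $m_i\uparrow10$ and $A_i\in\W_{m_i}$ with $\alpha(A_i)=\eta$. Put $L_i=L(m_i)$ and $b_i=b(m_i)>0$. By \eqref{well}, we have $-b_i\le F_i(A_i)<0$. Set $\eps_i=2b_i$ and $\delta_i=-F_i(A_i)/2$.

We claim that $A_i$ is $(\eps_i,\delta_i)$-almost-minimizing in all of $\R^3$ for large $i$. Suppose $\Theta_t$ is an $(\eps_i,\delta_i)$-deformation. Proposition \ref{ql} gives $F_i(\Theta_t)\le F_i(A_i)/2<0$ and $F_i(\Theta_1)<-2b_i$. By the first inequality, $\Theta_1$ lies in the well. Then \eqref{scale} and \eqref{well} give
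\[
F_i(\Theta_1)\ge-(|\Theta_1|/m_i)^{2/3}b_i>-2b_i ,
\]
which contradicts the second inequality. This proves the claim.

By Lemma \ref{shallow}, $A_i$ is therefore an almost-minimizing sequence with $(m_i,L_i)\to(10,e(10))$. Proposition \ref{compact} yields a fragmented equilibrium with volume $10$, energy $e(10)$, and $\alpha=\eta$. This contradicts Proposition \ref{class}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{near10} and Corollary \ref{formula}]
The fragmented equilibrium of Theorem \ref{main} is a limit of sets in $\W_m$. For $m$ close to $10$, Lemma \ref{shallow} and Proposition \ref{narrow} show that Proposition \ref{class} applies to it. It is not a ball, because its energy exceeds $e(m)$. So it is congruent to $\Omega^s$, where $|\Omega^s|=m$, and $L(m)=E(\Omega^s)$.

By Theorem \ref{Frank}, $s=\frac73R_*(1-\frac m{10})+O((10-m)^2)$. Substituting this into the expansion of $E(\Omega^s)$ and dividing by $P(B^m)=4\pi R_*^2+O(10-m)$ gives the corollary.
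\end{proof}

\appendix

\section{Interpolation}\label{A:interp}

Here we prove Lemma \ref{interp}. The slicing estimate in the proof is due to Falconer \cite{Fa}. For its use in interpolating between nearby sets, compare Chambers and Liokumovich \cite{ChL}.

\begin{proof}[Proof of Lemma \ref{interp}]
Let $f=\chi_{S\sd T}$ and $\sigma=|S\sd T|>0$. For $\omega\in S^2$, the function
\[
g_\omega(t)=\mathcal H^2\big((S\sd T)\cap\{x\cdot\omega=t\}\big)
\]
has Fourier transform $\tau\mapsto\hat f(\tau\omega)$. By Plancherel's theorem in polar coordinates, there is a direction $\omega$ with $\int_\R\tau^2|\hat f(\tau\omega)|^2\,d\tau\le C\sigma$. Also $|\hat f|\le\sigma$. Splitting the integral at $|\tau|=\sigma^{-1/3}$ and using Cauchy--Schwarz, we get
\[
\|g_\omega\|_{L^\infty}\le\int_\R|\hat f(\tau\omega)|\,d\tau\le C\sigma^{2/3}.
\]

Let $M$ have least perimeter among the sets between $S$ and $T$. Put
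\[
Y_t=(M\cap\{x\cdot\omega<t\})\cup(S\cap\{x\cdot\omega\ge t\}),\qquad -\infty\le t\le\infty .
\]
This is a path from $S$ to $M$ through sets between $S$ and $T$. The companion set $Y_t'$ in \eqref{cut} is also between $S$ and $T$, so $P(Y_t')\ge P(M)$. Since $M\sd S\subset S\sd T$, we obtain $P(Y_t)\le P(S)+C\sigma^{2/3}$ for almost every $t$. By lower semicontinuity this holds for every $t$. Join $T$ to $M$ in the same way.
\end{proof}

\section{Equilibria Near the Ball}\label{A:ball}

This appendix proves Proposition \ref{class}. Besides Theorem \ref{Frank}, we use three facts from \cite[Section 1.3]{F}. For $u\in C^{2,\beta}(S^2)$, let $\Phi(R,u)$ be $R^2$ times the function $H+\varphi-(2/R+4\pi R^2/3)$ on the radial graph of $R+u$, regarded as a function on $S^2$. Let $\mathcal Y_\ell$ be the space of spherical harmonics of degree $\ell$.
\begin{itemize}
\item[(a)] $\Phi$ is a smooth map from a neighborhood of $(R_*,0)$ in $\R\times C^{2,\beta}$ to $C^{0,\beta}$.
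\item[(b)] $D_u\Phi(R_*,0)$ is $-\Delta$ plus a compact operator. It acts on $\mathcal Y_\ell$ as multiplication by $(\ell-1)\big(\ell+2-\frac{20}{2\ell+1}\big)$. So its kernel is $\mathcal Y_1\oplus\mathcal Y_2$.
\item[(c)] For $p=(3\omega_3^2-1)/2$, the $\mathcal Y_2$ component of $D_u^2\Phi(R_*,0)[p,p]$ is not zero.
\end{itemize}
The symmetry argument below is familiar from $O(3)$-equivariant bifurcation theory \cite{GS}.

\begin{proof}[Proof of Proposition \ref{class}]
It is enough to consider a sequence of fragmented equilibria whose volumes tend to $10$, whose energies tend to $e(10)$, and for which $\alpha\to0$. By \eqref{vir}, the multipliers are bounded. After a translation, one fragment converges to $B^{10}$ in $L^1$, and the total volume of the others tends to $0$. By Lemma \ref{virial}, there is eventually only one fragment $(\Sigma_n,\Omega_n)$.

Since $D(\Omega_n)\to D(B^{10})$, we have $\area(\Sigma_n)\to P(B^{10})$. Any weak limit of the area measures dominates $\mu_{B^{10}}$, and hence equals it. The mean curvatures are bounded, so the monotonicity formula gives $\Sigma_n\to\partial B^{10}$ in the Hausdorff distance. By Allard's theorem and Schauder theory, $\Sigma_n$ is eventually a radial graph of multiplicity one, converging to $\partial B^{10}$ in $C^{2,\beta}$.

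The function $R\mapsto2/R+4\pi R^2/3$ has positive derivative at $R_*$. So we can choose $R_n\to R_*$ at which its value is the multiplier of $\Sigma_n$. After a small translation, $\Sigma_n$ is the graph of $R_n+u_n$, where $u_n\to0$, $u_n\perp\mathcal Y_1$, and $\Phi(R_n,u_n)=0$.

Identify $\mathcal Y_2$ with the traceless symmetric matrices $Q$. By (a), (b), and the implicit function theorem, the components of the equation $\Phi=0$ orthogonal to $\mathcal Y_1\oplus\mathcal Y_2$ determine a small $u\perp\mathcal Y_1$ as a smooth function $u(R,Q)$ of $R$ and its $\mathcal Y_2$ component $Q$. The $\mathcal Y_2$ component of the equation becomes $g(R,Q)=0$. Both $u$ and $g$ are $O(3)$-equivariant. Up to a factor, the only equivariant quadratic map of $\mathcal Y_2$ to itself is the traceless part of $Q^2$. Hence (c) gives
\[
g(R_*,Q)=\kappa\big(Q^2-\tfrac13\operatorname{tr}(Q^2)\,\mathrm{Id}\big)+O(|Q|^3),\qquad \kappa\ne0 .
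\]

Take $Q=\operatorname{diag}(q_1,q_2,q_3)$. By equivariance, $g=\operatorname{diag}(g_1,g_2,g_3)$, and
\[
g_1-g_2=(q_1-q_2)k_3,\qquad g_1-g_3=(q_1-q_3)k_2
\]
for smooth functions $k_2,k_3$ which are exchanged when $q_2$ and $q_3$ are. So $k_3-k_2=(q_2-q_3)k$ with $k$ smooth, and the expansion above shows that $k(R_*,0)=\kappa$. If $g=0$ and the $q_i$ are distinct, then $k_2=k_3=0$, and so $k=0$. This is impossible near $(R_*,0)$.

Thus, for large $n$, the matrix $Q$ associated to $u_n$ has a repeated eigenvalue. After a rotation, equivariance shows that $u_n$ depends only on $|\omega_3|$. By Theorem \ref{Frank}, $\Omega_n$ is a ball or one of the $\Omega^s$ with $s$ near $0$. Finally, $s\mapsto|\Omega^s|$ is strictly decreasing near $0$, so the volume determines $s$.
\end{proof}

\end{document}
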